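\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Hydrodynamic limit in the full range]{Hydrodynamic limit of the Gross-Pitaevskii equation\\ in the full range $1\ll n\ll 1/\e$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
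We show that solutions of the planar Gross-Pitaevskii equation with $n$ vortices of core size $\e$ converge to solutions of the incompressible Euler equations whenever $1\ll n\ll 1/\e$. Such limits were obtained by Jerrard and Spirn for $n\ll(\ln|\ln\e|)^{1/2}$ and by Serfaty for $|\ln\e|\ll n\ll1/\e$. Convergence holds for all well-prepared data if the initial vorticity is a bounded probability density or a generic probability measure of finite energy, and for suitable random data if it is an arbitrary such measure. It fails when $n\e$ is of order one.
\end{abstract}

\maketitle

\section{introduction}

This paper concerns the passage from the Gross-Pitaevskii equation
\begin{equation}\label{nls}
2iN\p_tu+\Delta u+\frac1{\e^2}u(1-|u|^2)=0,\qquad u:\R\times\R^2\to\C,\qquad N:=2\pi n,
\end{equation}
to the incompressible Euler equations
\begin{equation}\label{Euler}
\p_t\omega+v\cdot\nabla\omega=0,\qquad v=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},
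\end{equation}
as the core size $\e$ tends to $0$ and the number $n$ of vortices tends to infinity. Time has been scaled so that the fluid velocity is $j(u)/N$, where $j(u):=(iu,\nabla u)$ is the current and $(a,b):=\operatorname{Re}(a\bar b)$. The substitution $s=-t/(2N)$ turns \eqref{nls} into the equation studied in \cite{JS}.

Let $\calX$ be the set of probability measures on $\R^2$ with finite second moment and finite energy
\[
\calW(\omega):=-\iint\ln|x-y|\,d\omega(x)\,d\omega(y).
\]
It contains positive vortex sheets. It is complete for the distance
\[
d(\omega,\omega'):=W_2(\omega,\omega')+\|K*(\omega-\omega')\|_{L^2},
\]
where $W_2$ is the Wasserstein distance, and mollification shows that bounded densities are dense. We say that a sequence of configurations $a^n\in(\R^2)^n$ is \emph{well prepared for} $\omega_0\in\calX$ if
\begin{equation}\label{wp}
\frac1n\sum_k\delta_{a^n_k}\rightharpoonup\omega_0,\qquad
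\sup_n\frac1n\sum_k|a^n_k|^2<\infty,\qquad
-\frac1{n^2}\sum_{k\ne l}\ln|a^n_k-a^n_l|\to\calW(\omega_0).
\end{equation}
As a model vortex we take $\phi_\e(x)=f_\e(|x|)\,x/|x|$, where
\begin{equation}\label{profile}
0\le f_\e(r)\le\min\Big(1,\frac{Cr}\e\Big),\qquad f_\e=1\mbox{ for }r\ge\sqrt\e,\qquad
\int_{\R^2}|\nabla f_\e|^2+\frac{(1-f_\e^2)^2}{\e^2}\le C .
\end{equation}
Examples are $f_\e=\min(1,r/\e)$ and the energy-minimizing profile. Our main result is the following.

\begin{theorem}\label{T1}
There is a dense $G_\delta$ set $\calG\subset\calX$, containing every element of $\calX$ with bounded density, with the following property. To each $\omega_0\in\calG$ there corresponds a global weak solution $\omega$ of \eqref{Euler} with initial data $\omega_0$, equal to the Yudovich solution if $\omega_0$ is bounded, such that whenever
\[
n\to\infty,\qquad n\e_n\to0,
\]
and $(a^n)$ is well prepared for $\omega_0$, the solutions $u_n$ of \eqref{nls} with $\e=\e_n$ and
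\begin{equation}\label{data}
u_n(0,x)=\prod_{k=1}^n\phi_{\e_n}(x-a^n_k)
\end{equation}
satisfy
\begin{equation}\label{conv}
\sup_{0\le t\le T}\Big\|\frac{j(u_n(t))}{2\pi n}-K*\omega(t)\Big\|_{L^1+L^2(\R^2)}\to0\qquad\mbox{for every }T>0.
\end{equation}
In particular the rescaled vorticities $\frac1{2\pi n}\curl j(u_n)$ converge to $\omega$ in $W^{-1,1}_{loc}$, locally uniformly in time.
\end{theorem}

Here a weak solution is a weakly continuous curve in $\calX$ such that
\begin{equation}\label{weak}
\frac d{dt}\int\varphi\,d\omega=\frac12\iint K(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))\,d\omega\,d\omega
\qquad\mbox{for all }\varphi\in C_c^\infty(\R^2).
\end{equation}

The condition $n\e\to0$ cannot be relaxed: Proposition \ref{P.sharp} shows that the vorticity fails to converge to the Euler solution when $n\e$ has a positive limit, even for smooth radial $\omega_0$. In Theorem \ref{T.random} we treat \emph{every} $\omega_0\in\calX$, again for all $1\ll n\ll1/\e$, using random vortex locations.

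\subsection{earlier results}

For fixed $n$, the vortices of \eqref{nls} follow the point vortex system as $\e\to0$, see \cite{CJ,LX,BJS}. Jerrard and Spirn \cite{JS} made this quantitative on $\R^2$ and combined it with the mean-field limit of Schochet \cite{Sch2}. They obtained subsequential convergence to a weak solution of \eqref{Euler} for $\omega_0\in\calX$, provided that $1\ll n\ll(\ln|\ln\e|)^{1/2}$. For one family of random data, whose limit is a stationary Gaussian, they reached $n\le|\ln\e|^{1/(5+\delta)}$, and they asked whether random data can do the same for a general $\omega_0$. Theorem \ref{T.random} gives a positive answer.

Serfaty \cite{Se1} introduced a modulated energy for \eqref{nls} and proved convergence to Lipschitz solutions of the Euler equations for $|\ln\e|\ll n\ll1/\e$. The lower bound makes the self-energy $\pi n|\ln\e|$ of the vortices negligible compared with $n^2$. The regime $1\ll n\lesssim|\ln\e|$ is recorded as open by Duerinckx and Serfaty \cite{DS}, and we know of no later work that settles it. Theorem \ref{T1} covers this regime, and it does not require a Lipschitz velocity in any regime. For the point vortex system itself, the corresponding limits are due to Serfaty \cite{Se2} for Lipschitz velocities and to Rosenzweig \cite{Ro} for bounded vorticities.

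\begin{remark}
Theorem \ref{T1} does not contain the theorem of \cite{JS}. In their range of $n$, Jerrard and Spirn allow every $\omega_0\in\calX$, and they only need the energies in \eqref{wp} to be bounded. We do not know whether their statement holds in that generality for all $n\ll1/\e$.
\end{remark}

\subsection{infinite-energy solutions and the modulated energy}\label{ss.mod}

Let $U$ be a smooth function that equals $\big(\frac{x-x_0}{|x-x_0|}\big)^n$ outside a compact set, for some $x_0$. Bethuel and Smets \cite{BS} proved that for initial data in $U+H^1$, equation \eqref{nls} has a unique solution $u\in C(\R;U+H^1)$. All our solutions are of this kind. The data \eqref{data} qualify, with $x_0$ the center of mass of $a^n$.

For a vector field $A$ we write $\nabla_Au=\nabla u-iAu$ and, following \cite{Se1},
\[
H(u,A):=\int_{\R^2}\frac12|\nabla_Au|^2+\frac{(1-|u|^2)^2}{4\e^2}.
\]
We define the \emph{excess energy} by
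\begin{equation}\label{Y.def}
Y(u,A):=H(u,A)-\pi n|\ln\e|+C_0\,n\ln n+\e^2n^4 .
\end{equation}
The constant $C_0$ depends only on the number $M$ below. It is fixed in Proposition \ref{P.coer} so that $Y\ge n\ln n+\e^2n^4$. Theorem \ref{T1} is a consequence of the following estimate, in which $n$ and $\e$ are fixed.

\begin{theorem}\label{T2}
Assume that $\int\omega_0=1$, $\int|x|^2|\omega_0|<\infty$ and $\|\omega_0\|_{L^1}+\|\omega_0\|_{L^\infty}\le M$, and let $v$ be the velocity of the Yudovich solution of \eqref{Euler}. Let $n\ge3$ and $0<\e\le1/n$, let $u\in C(\R;U+H^1)$ solve \eqref{nls}, and set $y(t):=n^{-2}Y(u(t),Nv(t))$. There is $C=C(M)\ge1$ such that
\begin{equation}\label{stab}
y(t)+\Big\|\frac{j(u(t))}N-v(t)\Big\|_{L^1+L^2}^2\le C\,y(0)^{\exp(-C(1+t))}
\end{equation}
for all $t\ge0$ at which the right-hand side is at most $1$. If $\|\nabla v\|_{L^\infty}\le L$ on $[0,t]$, the same statement holds with right-hand side $Ce^{C(1+L)t}y(0)$.
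\end{theorem}

Thus for Lipschitz flows the error generated by the evolution is of order $\frac{\ln n}n+(\e n)^2$. No separation between vortices is assumed. Nor is a sign assumed on $\omega_0$, but for $n\lesssim|\ln\e|$ the term subtracted in \eqref{Y.def} is the correct self-energy only when almost all vortices are positive.

\subsection{organization of this paper}

The time derivative of $H$ is essentially $-\int\nabla v:(\nabla_Au\otimes\nabla_Au)$, and the problem is to bound it by $Y$ rather than by $H$. At a fixed time this cannot be done. Perturbing the phase $\vartheta$ of one vortex by $s\sin2\vartheta$, on scales between $\e$ and $1$, costs energy of order $s^2|\ln\e|$ but creates stress of order $s|\ln\e|$. Our proof never locates the vortices, and it has three parts.
\begin{itemize}
\item In Sections \ref{S.circles} and \ref{S.coer} we average the quantization of circulation over all circles. This gives a lower bound for the energy of the divergence-free part of the current in each band of frequencies. It combines the estimates on circles of Jerrard \cite{Je} and Sandier \cite{Sa} with the decomposition of the Coulomb energy due to Fefferman and de la Llave \cite{FL}.
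\item In Section \ref{S.stress} we bound the stress of the divergence-free part. We deform the configuration by $z\mapsto z+hV(z)$ with $h$ \emph{complex}, where $V$ is a mollification of $v$. The energy is harmonic in $h$ and bounded below, so Harnack's inequality bounds its derivative by the excess. This takes the place of the commutator estimate of \cite{Se2}. The use of Harnack's inequality along a holomorphic motion goes back to Astala \cite{As}, and harmonicity of logarithmic energies along such motions is used for instance in \cite{BC}.
\item The remaining term couples the vortices to sound waves. In Section \ref{S.acoustic} we show that it is a time derivative up to an error $O(Y)$. Related time averages appear in \cite{JS} and in low Mach number limits \cite{LM}.
\end{itemize}
Section \ref{S.prelim} contains preliminaries. Theorem \ref{T2} is proved in Section \ref{S.gron}, where bounded vorticity is handled by mollifying the velocity, as in \cite{Ro}. Section \ref{S.hydro} contains the proof of Theorem \ref{T1}, the random data, and the counterexample. The Baire category argument there is modelled on those of Lions \cite{Li} and Galeati \cite{Ga} for the Euler equations.

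\section{preliminaries}\label{S.prelim}

\subsection{notation}

Until Section \ref{S.hydro} we assume that $n\ge3$ and $0<\e\le1/n$, and $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $M$. We write $\ell=|\ln\e|$, $\rho=|u|^2$, $j=j(u)$, and $\|\cdot\|_q$ for the norm of $L^q(\R^2)$.

The Fourier transform is unitary, and the \emph{spectrum} of $f$ is the support of $\hat f$. We write $f_{\le\lambda}$ and $f_{>\lambda}$ for the sharp Fourier truncations of $f$ to $|\xi|\le\lambda$ and $|\xi|>\lambda$. We use Bernstein's inequalities freely, including $\|f_{\le\lambda}\|_2\lesssim\lambda\|f\|_1$. The Helmholtz projections are $\QQ=\nabla\Delta^{-1}\dv$ and $\PP=I-\QQ$.

A pair $(u,A)$ of $H^1_{loc}$ maps is \emph{admissible} if
\[
H(u,A)<\infty,\qquad\int\curl A=2\pi n,\qquad\|\curl A\|_{L^1\cap L^2}+\|A\|_{L^4\cap L^\infty}\lesssim n .
\]
For such a pair we set $j_A:=j-\rho A$, $(T_A)_{kl}:=((\nabla_Au)_k,(\nabla_Au)_l)$, and
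\[
G:=\int\frac12|\nabla|u||^2+\frac{(1-\rho)^2}{4\e^2},\qquad
\theta:=\max\Big(|u|,\frac12\Big),\qquad m:=\frac{j_A}{|u|\theta},
\]
with $m=0$ where $u=0$. Then $m\in L^2$, and
\begin{equation}\label{TA}
T_A=\nabla|u|\otimes\nabla|u|+\theta^2m\otimes m,\qquad H=G+\frac12\int\theta^2|m|^2 .
\end{equation}
Where $u=|u|e^{i\varphi}$ and $|u|>\frac12$, we have $m=\nabla\varphi-A$. We will often use
\begin{equation}\label{theta}
|\theta^2-1|\le|1-\rho|,\qquad\big||u|\theta-1\big|\le2|1-\rho|,\qquad\|1-\rho\|_2\le2\e\sqrt G .
\end{equation}

\subsection{the Euler solution and its mollification}\label{ss.euler}

Let $v$ be as in Theorem \ref{T2}. The $L^q$ norms of $\omega$ are conserved, see \cite{Yu,MB}. By Calder\'on-Zygmund theory, uniformly in time,
\[
\|v\|_{L^4\cap L^\infty}+\|\p_tv\|_{L^2\cap L^4}+\|p\|_{H^1}+\|\p_tp\|_2\lesssim1,\qquad\|\nabla v\|_q\lesssim q\quad(2\le q<\infty),
\]
where $p=(-\Delta)^{-1}\dv\dv(v\otimes v)$ is the pressure.

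Fix a radial Schwartz probability density $\eta$ with spectrum in $B_1$, and let $\eta_\delta=\delta^{-2}\eta(\cdot/\delta)$. For $1/n\le\delta\le1$ put $V=v*\eta_\delta$ and $p_\delta=p*\eta_\delta$. Then $V$ has spectrum in $B_n$, and
\[
\p_tV+V\cdot\nabla V+\nabla p_\delta=F:=\dv\big(V\otimes V-(v\otimes v)*\eta_\delta\big).
\]
We claim that
\begin{equation}\label{moll}
\|v-V\|_{L^2\cap L^\infty}+\|F\|_{L^2\cap L^\infty}\lesssim\sqrt\delta,\qquad
\|\nabla V\|_\infty\lesssim\ln\frac e\delta,\qquad\|\p_t\nabla V\|_\infty\lesssim n^{3/2}.
\end{equation}
The bound on $v-V$ follows from $\nabla v\in L^2\cap L^4$ and Morrey's inequality. The tensor inside $F$ is an average of squares of increments of $v$, so its $L^q$ norm is at most $C\delta^2\|\nabla v\|_{2q}^2$. Its spectrum lies in $B_{2/\delta}$. Hence $\|F\|_{L^2\cap L^4}\lesssim\delta$ and $\|F\|_\infty\lesssim\sqrt\delta$. Finally, $\|\nabla V\|_\infty\lesssim q\delta^{-2/q}$, where we take $q=2+\ln(1/\delta)$, and $\|\p_t\nabla V\|_\infty\lesssim\delta^{-3/2}\|\p_tv\|_4$.

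\subsection{evolution of the modulated energy}

After a translation, $x_0=0$. Fix a smooth field $A_0=a(|x|)x^\perp$ equal to $j(U)$ outside a compact set, and radial cutoffs $\chi_R=\chi(\cdot/R)$ with $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. The renormalized energy
\[
\mathbb E(u):=\lim_{R\to\infty}\int\chi_R\Big(\frac12|\nabla u|^2+\frac{(1-\rho)^2}{4\e^2}-\frac12|\nabla U|^2\Big)
\]
is finite and conserved, see \cite{BS} and \cite[Section 2.3]{JS}. We also have the local conservation laws
\begin{equation}\label{cons}
N\p_t\rho+\dv j=0,\qquad
N\p_tj+\dv(\nabla u\otimes\nabla u)+\nabla\Big(\frac{\rho^2-1}{4\e^2}-\frac{\Delta\rho}4\Big)=0 .
\end{equation}
The quantities $\rho-1$, $j-A_0$ and $\nabla u\otimes\nabla u$ are continuous in time with values in $L^2$, $L^{4/3}+L^2$ and $L^1+L^2$ respectively. So \eqref{cons} holds in $H^{-3}$ and may be tested against any function in $H^\infty:=\cap_kH^k$.

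Since $\omega_0$ has mass one and a finite first moment, $Nv(0)-A_0\in L^2$. As $\p_tv$ is bounded in $L^2$, the pairs $(u(t),Nv(t))$ and $(u(t),NV(t))$ are admissible for all $t$, and the next lemma applies to $V$. It is a form of the identity in \cite{Se1}.

\begin{lemma}\label{L.id}
If $A=NV$ is divergence-free and $A_1:=A-A_0\in C^1(\R;H^\infty)$, then
\[
\frac d{dt}H(u,A)=-\int\nabla V:T_A-N\int j_A\cdot(\p_tV+V\cdot\nabla V).
\]
\end{lemma}

\begin{proof}
Expanding the square, $H=\lim_{R\to\infty}H_R$, where
\[
H_R:=\mathbb E(u)+\frac12\int\big(|\nabla U|^2-|A_0|^2+|A_1|^2+(\rho-1)|A|^2\big)-\int(\chi_RA_0+A_1)\cdot(j-A_0).
\]
The field $\chi_RA_0+A_1$ is divergence-free, and both it and $|A|^2$ belong to $H^\infty$. By \eqref{cons},
\[
\frac{dH_R}{dt}=-\frac1N\int\nabla(\chi_RA_0+A_1):\nabla u\otimes\nabla u+\frac1N\int j\cdot\nabla\frac{|A|^2}2-\int j_A\cdot\p_tA .
\]
We may let $R\to\infty$, because $\nabla(\chi_RA_0)\to\nabla A_0$ in $L^2\cap L^\infty$. The lemma follows from the pointwise identity
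\[
\nabla V:T_A=\nabla V:\nabla u\otimes\nabla u-Nj\cdot\nabla\frac{|V|^2}2-Nj_A\cdot(V\cdot\nabla V).\qedhere
\]
\end{proof}

\section{Energy bounds on circles}\label{S.circles}

In this section and the next two, $(u,A)$ is any admissible pair and time plays no role.

Let $J_1$ be the Bessel function. We recall that $J_1>0$ on $(0,2]$, that $J_1(s)^2\lesssim\min(s^2,1/s)$, and that $\int_0^\infty J_1(s)^2\frac{ds}s=\frac12$. Define
\[
\kappa_{a,b}(\xi):=\int_a^bJ_1(r|\xi|)^2\,\frac{dr}r\quad\mbox{if }a<b,\qquad\kappa_{a,b}:=0\quad\mbox{if }a\ge b .
\]
Then $0\le\kappa_{a,b}\le\frac12$, and for a universal $c>0$,
\begin{equation}\label{gap}
\tfrac12-\kappa_{a,b}(\xi)\ge c\qquad\mbox{if }a|\xi|\ge1\mbox{ or }b|\xi|\le1 .
\end{equation}

\begin{lemma}\label{L.circ}
There is a universal constant $C_*$ such that for $a\ge\e$ and $0<b\le n^{-1/2}$,
\[
\int\kappa_{a,b}|\widehat{\PP m}|^2\,d\xi\ \ge\ \pi n\ln\frac ba-C_*\frac\e aG-Cn .
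\]
\end{lemma}

\begin{proof}
We may assume that $a<b$.

1. For $r\ge\e$ define
\[
\gamma_r(x):=\frac1{2\pi}\int_{\p B_r(x)}m\cdot\tau,\qquad\beta_r(x):=\frac1{2\pi}\int_{B_r(x)}\curl A,\qquad d_r:=\gamma_r+\beta_r .
\]
Since $\gamma_r=\frac1{2\pi}\mathbf 1_{B_r}*\curl m$, we have
\begin{equation}\label{gammahat}
\hat\gamma_r(\xi)=rJ_1(r|\xi|)\,\frac{i\xi^\perp}{|\xi|}\cdot\hat m(\xi),\qquad
r^{-2}\|\gamma_r\|_2^2=\int J_1(r|\xi|)^2|\widehat{\PP m}|^2d\xi .
\end{equation}
Admissibility gives $\int\beta_r=\pi nr^2$ and $\|\beta_r\|_{L^1\cap L^2}\lesssim nr^2$.

2. For almost every $x$, the restriction of $u$ to $\p B_r(x)$ is in $H^1$. Let $\calB_r$ be the set of $x$ for which $\min_{\p B_r(x)}|u|\le\frac12$. If $x\notin\calB_r$, then $d_r(x)$ is the degree of $u$ on $\p B_r(x)$, so it is an integer.

If $x\in\calB_r$, then either $|u|\le\frac34$ on the whole circle, or $|u|$ passes from $\frac12$ to $\frac34$ along it. In both cases the integrand of $G$ has integral at least $c/\e$ over the circle. We use $r\ge\e$ in the first case, and $\frac12|\nabla|u||^2+\frac{(1-\rho)^2}{4\e^2}\ge\frac{|1-\rho||\nabla|u||}{\sqrt2\e}$ in the second. Integrating in $x$,
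\begin{equation}\label{bad}
|\calB_r|\le C\e rG .
\end{equation}

3. We have $|d_r|\le d_r^2+\mathbf 1_{\calB_r}$. Hence $\gamma_r\in L^1$, with
\begin{equation}\label{gammaL1}
\|\gamma_r\|_1\le\|\beta_r\|_1+\|d_r\|_2^2+|\calB_r| .
\end{equation}
So $\hat\gamma_r$ is continuous. By \eqref{gammahat}, $\hat\gamma_r/|\xi|\in L^2$, which forces $\hat\gamma_r(0)=0$. Therefore $\int d_r=\pi nr^2$. Now $d^2-d\ge0$ for integers and $d^2-d\ge-\frac14$ for reals, so
\[
\|d_r\|_2^2\ge\pi nr^2-\tfrac14|\calB_r| .
\]
Let $s$ be the square root of the positive part of the right-hand side. Then $\|\gamma_r\|_2\ge s-\|\beta_r\|_2$, and so
\[
\|\gamma_r\|_2^2\ge s^2-2s\|\beta_r\|_2\ge\pi nr^2-C_*\e rG-Cn^{3/2}r^3 .
\]
Integrate against $dr/r^3$ over $(a,b)$ and use \eqref{gammahat}.
\end{proof}

Fix a universal $k_0\ge\max(1,2C_*)$ with $\int_{k_0}^\infty J_1^2\frac{ds}s\le\frac1{16}$. For $0<\lambda\le1/\e$, Lemma \ref{L.circ} gives
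\begin{equation}\label{lower}
\int\kappa_{k_0/\lambda,\,n^{-1/2}}|\widehat{\PP m}|^2\ \ge\ \pi n\ell-\pi n\ln\frac1{\e\lambda}-\frac G2-C_1n\ln n
\end{equation}
for some $C_1=C_1(M)$. Taking $\lambda=1/\e$, we obtain
\begin{equation}\label{lowerP}
\frac12\|\PP m\|_2^2\ge\pi n\ell-\frac G2-C_1n\ln n,
\end{equation}
and hence
\begin{equation}\label{X.def}
X:=\frac12\|m\|_2^2+G-\pi n\ell+(C_1+1)n\ln n\ \ge\ \frac12\|\QQ m\|_2^2+\frac G2+n\ln n .
\end{equation}
The quantity $X$ is the excess energy without the weight $\theta^2$. It controls how $m$ is distributed among frequencies.

\begin{lemma}\label{L.freq}
We have
\begin{align}
\|m_{>\lambda}\|_2^2&\lesssim X+n\ln\frac1{\e\lambda}&&\mbox{for }0<\lambda\le1/\e,\label{high}\\
\|m_{\le\lambda}\|_2^2&\lesssim X+n\ln\lambda&&\mbox{for }\lambda\ge1,\label{low}\\
\|m\|_{L^1+L^2}&\lesssim\sqrt X+X/n .\label{mL1}
\end{align}
\end{lemma}

\begin{proof}
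1. By \eqref{X.def} it suffices to consider $\PP m$. Subtracting \eqref{lower} from $\frac12\|\PP m\|_2^2$ and using \eqref{gap} gives \eqref{high}. The same argument, using Lemma \ref{L.circ} with $a=k_0\e$ and $b=\min(1/\lambda,n^{-1/2})$, gives \eqref{low}.

2. Let $\Delta_\lambda$, for dyadic $\lambda$, be smooth Littlewood-Paley projections with symbols supported in $\lambda/2\le|\xi|\le2\lambda$. Suppose that $n\le\lambda\le1/\e$, and put $r=1/\lambda$. By \eqref{gammahat} and \eqref{low},
\[
r^{-2}\|\gamma_r\|_2^2\lesssim\sum_{k\ge0}2^{-k}\|m_{\le2^k\lambda}\|_2^2\lesssim X+n\ln\lambda .
\]
Then \eqref{bad} and \eqref{gammaL1} give $\|\gamma_r\|_1\lesssim\lambda^{-2}(X+n\ln\lambda)$. Since $J_1>0$ on $[\frac12,2]$, \eqref{gammahat} shows that $\Delta_\lambda\PP m$ is the convolution of $\gamma_r$ with a kernel of $L^1$ norm $C\lambda$. Thus
\[
\sum_{n\le\lambda\le1/\e}\|\Delta_\lambda\PP m\|_1\lesssim\sum_{\lambda\ge n}\frac{X+n\ln\lambda}\lambda\lesssim\frac Xn .
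\]
The rest of $\PP m$ has spectrum in $\{|\xi|\le2n\}\cup\{|\xi|\ge1/(2\e)\}$. Its $L^2$ norm is $\lesssim\sqrt X$, by \eqref{high} and \eqref{low}.
\end{proof}

\section{Coercivity of the excess energy}\label{S.coer}

We next restore the weight $\theta^2$. No upper bound on $|u|$ is available, so we split $m$ at a frequency $\Lambda$, writing
\[
m^\flat:=m_{\le\Lambda},\qquad m^\sharp:=m_{>\Lambda}.
\]

\begin{proposition}\label{P.coer}
There is $C_0=C_0(M)$ such that $Y=Y(u,A)$ satisfies $Y\ge n\ln n+\e^2n^4$ and $X\lesssim Y$. If moreover $Y\le n^2$ and
\[
\Lambda=\frac1{\e n},\qquad\mbox{so that}\quad\e\Lambda\sqrt Y\le1,
\]
then
\begin{gather}
G+\|\QQ m\|_2^2+\|m_{\le4n}\|_2^2+\int\theta^2|m^\sharp|^2+\int|1-\rho||m^\flat|^2\lesssim Y,\label{c1}\\
\|g\|_4\lesssim\sqrt{\Lambda Y},\qquad\|g\|_\infty\lesssim\Lambda\sqrt Y\qquad\mbox{whenever }|\hat g|\le|\widehat{m^\flat}|,\label{c2}\\
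\|j-A\|_{L^1+L^2}+\|j_A\|_{L^1+L^2}\lesssim\sqrt Y .\label{c3}
\end{gather}
In addition, $f:=j-A-m$ can be written as $f_1+f_2$ with
\begin{equation}\label{c4}
\|f_1\|_1\lesssim\e Y,\qquad\|f_2\|_2\lesssim\sqrt Y,\qquad\|f_2\|_{4/3}\lesssim\e\sqrt Y\big(\sqrt{\Lambda Y}+n\big).
\end{equation}
\end{proposition}

\begin{proof}
1. For now let $\Lambda\in(0,1/\e]$ be arbitrary, and put $Z:=X+n\ln\frac1{\e\Lambda}$. By \eqref{high}, $\|m^\sharp\|_2^2\lesssim Z$, and the part of $m$ with frequencies $2^{-k-1}\Lambda<|\xi|\le2^{-k}\Lambda$ has squared $L^2$ norm $\lesssim(1+k)Z$. Summing Bernstein's inequality over $k\ge0$, we get
\begin{equation}\label{bern}
\|g\|_4\lesssim\sqrt{\Lambda Z},\qquad\|g\|_\infty\lesssim\Lambda\sqrt Z\qquad\mbox{whenever }|\hat g|\le|\widehat{m^\flat}| .
\end{equation}
Together with \eqref{theta} and \eqref{X.def}, this gives
\begin{equation}\label{R}
\calR:=\int|1-\rho||m^\flat|\big(|m^\flat|+|m^\sharp|\big)\lesssim\e\Lambda\sqrt X\,Z .
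\end{equation}

2. Since $m^\flat$ and $m^\sharp$ are orthogonal, \eqref{TA} and \eqref{theta} imply that
\[
H\ge G+\frac12\|m^\flat\|_2^2+\frac12\int\theta^2|m^\sharp|^2-\calR .
\]
By \eqref{lower} with $\lambda=\Lambda$, and the choice of $k_0$,
\[
D:=\frac12\|m^\flat\|_2^2+\frac1{16}\|m^\sharp\|_2^2+\frac G2-\pi n\ell+\pi n\ln\frac1{\e\Lambda}+C_1n\ln n\ \ge0 .
\]
Using $\theta^2\ge\frac14$, we find that
\begin{align*}
D+\frac G2+\frac14\int\theta^2|m^\sharp|^2&\le H-\pi n\ell+\pi n\ln\frac1{\e\Lambda}+C_1n\ln n+\calR,\\
X&\le D+\frac G2+2\int\theta^2|m^\sharp|^2+n\ln n .
\end{align*}
Therefore
\begin{equation}\label{key}
X+\int\theta^2|m^\sharp|^2\le12\Big(H-\pi n\ell+\pi n\ln\frac1{\e\Lambda}+(C_1+1)n\ln n+\calR\Big).
\end{equation}

3. Choose $\Lambda=c/(\e\sqrt X)$, with $c=c(M)\le1$ so small that \eqref{R} gives $12\calR\le Z/4$. For every $\sigma>0$ we have $n\ln(\sqrt X/c)\le\sigma X+C_\sigma n\ln n$. Taking $\sigma$ small, \eqref{key} yields
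\[
X\le24(H-\pi n\ell)+Cn\ln n .
\]
This proves the first assertion, for $C_0$ large.

4. Now assume that $Y\le n^2$ and take $\Lambda=1/(\e n)$. Then $Z\lesssim Y$, and $\calR\lesssim Y$ by \eqref{R}. So \eqref{c1} follows from \eqref{X.def}, \eqref{low} and \eqref{key}, and \eqref{c2} follows from \eqref{bern}. Since $j=|u|\theta m+\rho A$, we may take
\[
f_1=(|u|\theta-1)m^\sharp,\qquad f_2=(|u|\theta-1)m^\flat+(\rho-1)A .
\]
Then \eqref{c4} follows from \eqref{theta}, \eqref{c1}, \eqref{c2} and H\"older's inequality. Finally, \eqref{c3} follows from \eqref{mL1}, \eqref{c4} and $\|(\rho-1)A\|_2\lesssim\e n\sqrt Y$.
\end{proof}

\section{Bounds on the stress tensor}\label{S.stress}

Let $V$ be a smooth, bounded, divergence-free vector field with Lipschitz constant $L=\|\nabla V\|_\infty\in(0,\infty)$. We start with the divergence-free part of $m$.

\begin{lemma}\label{L.harnack}
For every admissible pair,
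\[
\Big|\int\nabla V:\PP m\otimes\PP m\Big|\lesssim LX .
\]
\end{lemma}

\begin{proof}
1. Identify $\R^2$ with $\C$. For $h\in\C$ with $|h|\le1/(2L)$, the map $\Phi_h(z):=z+hV(z)$ is a diffeomorphism with $|D\Phi_h-I|\le\frac12$. We transport $u$ as a function, and $A$ and $m$ as one-forms:
\[
u^h:=u\circ\Phi_h^{-1},\qquad A^h:=(D\Phi_h^{-T}A)\circ\Phi_h^{-1},\qquad m^h:=(D\Phi_h^{-T}m)\circ\Phi_h^{-1}.
\]
The measure $\curl A^h$ is the push-forward of $\curl A$ by $\Phi_h$. So $(u^h,A^h)$ is admissible, with constants larger by a universal factor. Its associated field is $m^h$, and $G(u^h)\le CG(u)$. By \eqref{lowerP} applied to this pair, and by \eqref{X.def},
\begin{equation}\label{Fbounds}
\calF(h):=\frac12\|\PP m^h\|_2^2\ge\pi n\ell-CX,\qquad\calF(0)\le\pi n\ell+X .
\end{equation}

2. We claim that for any $m\in L^2$ the function $\calF$ is harmonic in $|h|<1/(2L)$, and that its derivative in the real direction is
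\begin{equation}\label{Fprime}
\p_1\calF(0)=-\int\nabla V:\PP m\otimes\PP m .
\end{equation}
The maps $m\mapsto m^h$ are uniformly bounded on $L^2$, and uniform limits of harmonic functions converge together with their derivatives. So we may assume that $m\in C_c^\infty$. Then $\mu:=\curl m$ has mean zero, and $\curl m^h$ is its push-forward. Hence
\[
\calF(h)=\calF(0)-\frac1{4\pi}\iint\ln\Big|1+h\,\frac{V(z)-V(z')}{z-z'}\Big|\,\mu(z)\mu(z')\,dz\,dz' .
\]
The difference quotient has modulus at most $L$, so the integrand is harmonic in $h$. Writing $\PP m=\nabla^\perp\psi$ with $\Delta\psi=\mu$, we compute
\begin{align*}
\p_1\calF(0)&=-\frac1{4\pi}\iint\frac{(z-z')\cdot(V(z)-V(z'))}{|z-z'|^2}\,\mu(z)\mu(z')\\
&=-\int(V\cdot\nabla\psi)\Delta\psi=\int\nabla V:\nabla\psi\otimes\nabla\psi .
\end{align*}
This is \eqref{Fprime}, because $\nabla V$ is trace-free.

3. A nonnegative harmonic function $g$ on a disk of radius $R$ centered at $0$ satisfies $|\nabla g(0)|\le2g(0)/R$. Apply this to $\calF-\pi n\ell+CX$ and use \eqref{Fbounds}.
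\end{proof}

From now on $\Lambda=1/(\e n)$, and $\Pi$ is the sharp Fourier projection onto $4n<|\xi|\le\Lambda$. If $\Lambda\le4n$, then $\Pi=0$. We set
\[
S:=\nabla V+\nabla V^T,\qquad w:=\PP\Pi(j-A).
\]
The next result isolates the only part of the stress that is not controlled by $Y$.

\begin{proposition}\label{P.stress}
If $Y\le n^2$ and $V$ has spectrum in $B_n$, then
\[
\Big|\int\nabla V:T_A-\int\QQ(Sw)\cdot(j-A)\Big|\lesssim LY .
\]
\end{proposition}

\begin{proof}
1. We have $|\theta^2-1||m|^2\lesssim|1-\rho||m^\flat|^2+\theta^2|m^\sharp|^2$. So \eqref{TA} and \eqref{c1} give
\[
\int\nabla V:T_A=\int\nabla V:m\otimes m+O(LY).
\]
Write $m=\PP m+\QQ m$. By Lemma \ref{L.harnack} and \eqref{c1}, only the cross term $\int S\,\PP m\cdot\QQ m$ can exceed $O(LY)$. Also $\|m-\Pi m\|_2^2\lesssim Y$ by \eqref{c1}. Thus
\[
\int\nabla V:T_A=\int g\cdot m+O(LY),\qquad g:=\QQ(S\,\PP\Pi m).
\]
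If $\Pi=0$ we are done, so we assume that $\Lambda>4n$.

2. Since $j-A=m+f$,
\[
\int\QQ(Sw)\cdot(j-A)-\int g\cdot m=\int\QQ(S\,\PP\Pi f)\cdot(m+f)+\int g\cdot f .
\]
Both $g$ and $S\,\PP\Pi f$ have spectrum in $B_{2\Lambda}$. By \eqref{c4},
\begin{equation}\label{flow}
\|f_{\le2\Lambda}\|_2\lesssim\Lambda\e Y+\sqrt Y\lesssim\sqrt Y .
\end{equation}
So the first integral on the right is at most $2L\|\Pi f\|_2(\|\QQ m\|_2+\|f_{\le2\Lambda}\|_2)\lesssim LY$.

For the second, \eqref{c2} and the boundedness of $\QQ$ on $L^4$ give $\|g\|_4\lesssim L\sqrt{\Lambda Y}$. Bernstein's inequality then gives $\|g\|_\infty\lesssim L\Lambda\sqrt Y$. By \eqref{c4},
\[
\Big|\int g\cdot f\Big|\le\|g\|_\infty\|f_1\|_1+\|g\|_4\|f_2\|_{4/3}\lesssim LY\big(\e\Lambda\sqrt Y+\e n\sqrt\Lambda\big)\lesssim LY.\qedhere
\]
\end{proof}

\section{Bounds on the acoustic part of the current}\label{S.acoustic}

We return to a solution $u$ of \eqref{nls}. Let $V=v*\eta_\delta$ be as in Section \ref{ss.euler}, and let $A=NV$, $L=\|\nabla V(t)\|_\infty$ and $Y=Y(u(t),A(t))$. Define the corrector
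\[
\calC(t):=N\int(\rho-1)\zeta,\qquad\zeta:=\Delta^{-1}\dv(Sw).
\]
The spectrum of $Sw$ lies in $3n\le|\xi|\le2\Lambda$. By \eqref{cons}, $\zeta\in C^1(\R;H^\infty)$ and $\calC$ is $C^1$.

\begin{proposition}\label{P.ac}
At every time at which $Y\le n^2$,
\[
|\calC|\lesssim\e\ell^{3/2}Y,\qquad\Big|\int\nabla V:T_A-\frac{d\calC}{dt}\Big|\lesssim(1+L)Y .
\]
\end{proposition}

\begin{proof}
If $\Pi=0$, this is Proposition \ref{P.stress}. So we assume that $\Lambda>4n$, which implies $n\le\e^{-1/2}$.

1. By \eqref{X.def} and \eqref{flow}, $\|w\|_2\le\|m\|_2+\|\Pi f\|_2\lesssim\sqrt{\ell Y}$. Hence $\|\zeta\|_2\lesssim L\sqrt{\ell Y}/n$. Since $\|\rho-1\|_2\lesssim\e\sqrt Y$, and $L\lesssim\ln n\le\ell$ by \eqref{moll}, the bound on $\calC$ follows.

2. As $\QQ(Sw)=\nabla\zeta$, conservation of mass gives
\[
\int\QQ(Sw)\cdot(j-A)=N\int\zeta\,\p_t\rho=\frac{d\calC}{dt}-N\int(\rho-1)\p_t\zeta .
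\]
In view of Proposition \ref{P.stress}, it remains to prove that
\begin{equation}\label{goal}
\e N\|\p_t\zeta\|_2\lesssim(1+L)\sqrt Y .
\end{equation}
The contribution of $\p_tS$ to the left-hand side is, by \eqref{moll},
\[
\lesssim\e\|\p_tS\|_\infty\|w\|_2\lesssim\e n^{3/2}\sqrt{\ell Y}\lesssim\sqrt Y .
\]

3. We turn to the contribution of $\p_tw$. If $\varphi$ has spectrum in $|\xi|\ge3n$, then
\[
\|\nabla(S\varphi)\|_2\le\|S\|_\infty\|\nabla\varphi\|_2+\|\nabla S\|_\infty\|\varphi\|_2\lesssim L\|\nabla\varphi\|_2,
\]
because $\|\nabla S\|_\infty\lesssim nL$. By duality, $\|S\p_tw\|_{\dot H^{-1}}\lesssim L\|\p_tw\|_{\dot H^{-1}}$. Since $\Pi\p_tA=0$ and $\PP$ annihilates gradients, \eqref{cons} gives $N\p_tw=-\PP\Pi\dv(\nabla u\otimes\nabla u)$. Therefore
\begin{equation}\label{dw}
N\|\Delta^{-1}\dv(S\p_tw)\|_2\lesssim L\|\Pi(\nabla u\otimes\nabla u)\|_2 .
\end{equation}
Pointwise,
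\[
|\nabla u|^2\lesssim\Big[|\nabla|u||^2+\theta^2|m^\sharp|^2+|1-\rho||m^\flat|^2\Big]+\Big[|m^\flat|^2+\rho|A|^2\Big].
\]
The first bracket has $L^1$ norm $\lesssim Y$ by \eqref{c1}. The second has $L^2$ norm $\lesssim\Lambda Y+n^2$ by \eqref{c2}, and $n^2\le\Lambda Y$. Splitting $\nabla u\otimes\nabla u$ accordingly, we get $\|\Pi(\nabla u\otimes\nabla u)\|_2\lesssim\Lambda Y$. So $\e$ times the left-hand side of \eqref{dw} is $\lesssim L\e\Lambda Y\le L\sqrt Y$. This proves \eqref{goal}.
\end{proof}

\section{The Gr\"onwall argument}\label{S.gron}

\begin{proof}[Proof of Theorem \ref{T2}]
Since $y(0)\ge1/n$, there is nothing to prove for bounded $n$ if $C$ is large. So we may assume that $n$ is large, and hence that $\e$ is small.

1. Let $1/n\le\delta\le1$ and $V=v*\eta_\delta$. Let $(A,A')$ be either $(Nv,NV)$ or $(NV,Nv)$, and put $g=A-A'$. Then
\[
H(u,A')-H(u,A)=\int j_A\cdot g+\frac12\int\rho|g|^2 ,
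\]
and $\|g\|_{L^2\cap L^\infty}\lesssim n\sqrt\delta$ by \eqref{moll}. It follows from \eqref{c3} and \eqref{theta} that
\begin{equation}\label{compare}
Y(u,A')\lesssim Y(u,A)+n^2\delta\qquad\mbox{if }Y(u,A)\le n^2 .
\end{equation}

2. Assume that $y(t_0)\le\delta$, and let $L$ bound $\|\nabla V\|_\infty$ on $[t_0,t]$. We claim that, for some $C_2=C_2(M)$,
\begin{equation}\label{step}
y(t)\le C_2\,\delta\,e^{C_2(1+L)(t-t_0)}\qquad\mbox{provided that the right-hand side is at most }1 .
\end{equation}
Let $A=NV$ and $Y(t)=Y(u(t),A(t))$. By \eqref{compare}, $Y(t_0)\lesssim n^2\delta$. Conservation of mass gives
\[
N\int j_A\cdot\nabla p_\delta=N^2\frac d{dt}\int(\rho-1)p_\delta-N^2\int(\rho-1)(\p_tp_\delta+V\cdot\nabla p_\delta).
\]
Set $\widetilde Y:=Y+\calC-N^2\int(\rho-1)p_\delta$. By Lemma \ref{L.id},
\[
\frac{d\widetilde Y}{dt}=\Big(\frac{d\calC}{dt}-\int\nabla V:T_A\Big)-N^2\int(\rho-1)(\p_tp_\delta+V\cdot\nabla p_\delta)-N\int j_A\cdot F .
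\]
Suppose that $Y\le n^2$. The first term is $O((1+L)Y)$ by Proposition \ref{P.ac}. The second is $O(\e n^2\sqrt Y)=O(Y)$, since $Y\ge\e^2n^4$. The third is $O(n\sqrt{\delta Y})$ by \eqref{moll} and \eqref{c3}. Thus
\[
\frac{d\widetilde Y}{dt}\lesssim(1+L)Y+n^2\delta .
\]
Moreover, since $\e$ is small and $\e^2n^4\le Y(t_0)\lesssim n^2\delta$,
\[
|\widetilde Y-Y|\le C\e\ell^{3/2}Y+C\e n^2\sqrt Y\le\tfrac12Y+Cn^2\delta .
\]
Gr\"onwall's inequality gives $Y(t)\le Cn^2\delta e^{C(1+L)(t-t_0)}$ for as long as $Y\le n^2$. By continuity, this holds for as long as the bound itself is less than $n^2$. Another application of \eqref{compare} proves \eqref{step}.

3. If $v$ is Lipschitz, then $\|\nabla V\|_\infty\le\|\nabla v\|_\infty$, and we apply \eqref{step} once, with $t_0=0$ and $\delta=y(0)$.

In general $1+L\lesssim\ln(e/\delta)$ by \eqref{moll}. Taking $\delta=y(t_0)$ in \eqref{step}, we find $\tau>0$ and $C_3\ge1$, depending only on $M$, such that
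\[
y(t)\le C_3\,y(t_0)^{1/2}\qquad\mbox{for }t_0\le t\le t_0+\tau,
\]
provided that the right-hand side is at most $1$. By induction, $y(t)\le C_3^2\,y(0)^{2^{-k}}$ for $t\le k\tau$, under the same proviso. In both cases the bound on $j(u)/N-v$ follows from \eqref{c3}.
\end{proof}

\section{hydrodynamic limit}\label{S.hydro}

\subsection{deterministic initial data}

We first compute the energy of the data \eqref{data}. No relation between $n$ and $\e$ is needed here. In this section constants may depend on the data, but not on $n$ or $\e$.

\begin{lemma}\label{L.data}
Let $(a^n)$ be well prepared for $\omega_0\in\calX$, let $\e_n\to0$, and let $\bar\omega_0\in\calX$ have bounded density. Then
\[
\limsup_{n\to\infty}\frac1{n^2}\Big(H\big(u_n(0),NK*\bar\omega_0\big)-\pi n|\ln\e_n|\Big)\le2\pi^2\|K*(\omega_0-\bar\omega_0)\|_2^2 .
\]
\end{lemma}

\begin{proof}
We drop the index $n$, and write $u=u_n(0)$ and $A=NK*\bar\omega_0$.

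1. Let $\nu$ be the number of pairs $k\ne l$ with $|a_k-a_l|\le2\sqrt\e$. Since $s^2-\ln s>0$ for all $s>0$, \eqref{wp} gives
\[
\nu\ln\frac1{2\sqrt\e}\le\sum_{k\ne l}\big(|a_k-a_l|^2-\ln|a_k-a_l|\big)\le Cn^2 .
\]
So $\nu=o(n^2)$. With $f_k=f_\e(|\cdot-a_k|)$ we have $|\nabla|u||\le\sum|\nabla f_k|$ and $0\le1-\rho\le\sum(1-f_k^2)$. By \eqref{profile} and the Cauchy-Schwarz inequality, $G\le C(n+\nu)=o(n^2)$.

2. Let $\sigma_k$ be the uniform probability measure on $\p B_\e(a_k)$. Then $K*\sigma_k$ equals $K(\cdot-a_k)$ outside $B_\e(a_k)$ and vanishes inside. Put
\[
h:=2\pi K*\Big(\sum_k\sigma_k-n\bar\omega_0\Big),\qquad g:=\frac C\e\sum_k\mathbf 1_{B_\e(a_k)} .
\]
By \eqref{profile}, $|j_A|/|u|\le|h|+g$. Clearly $\|g\|_2^2\le C(n+\nu)$. On $B_\e(a_k)$, the field $2\pi K*\sigma_l$ is bounded by $1/\e$, and by $1/\sqrt\e$ if $|a_k-a_l|>2\sqrt\e$. Hence $\int g|h|\le C(\nu+\sqrt\e\,n^2)$. It follows that $H\le\frac12\|h\|_2^2+o(n^2)$.

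3. The potential $\Psi:=-\ln|\cdot|*\bar\omega_0$ is Lipschitz and grows logarithmically. Since $-\ln|\cdot|$ is superharmonic,
\begin{equation}\label{smear}
\frac12\|h\|_2^2\le\pi n|\ln\e|-\pi\sum_{k\ne l}\ln|a_k-a_l|-2\pi n\sum_k\Psi(a_k)+\pi n^2\calW(\bar\omega_0)+C\e n^2 .
\end{equation}
By \eqref{wp}, the terms after the first, divided by $n^2$, converge to
\[
\pi\Big(\calW(\omega_0)-2\int\Psi\,d\omega_0+\calW(\bar\omega_0)\Big)=2\pi^2\|K*(\omega_0-\bar\omega_0)\|_2^2 .\qedhere
\]
\end{proof}

Well-prepared sequences always exist. Indeed, if $b_1,b_2,\ldots$ are independent with law $\omega_0\in\calX$, then $\ln|b_1-b_2|$ is integrable. By the strong law of large numbers and its version for $U$-statistics \cite{Ho},
\begin{equation}\label{iid}
a^n=(b_1,\ldots,b_n)\quad\mbox{is almost surely well prepared for }\omega_0 .
\end{equation}

We also need the compactness theorem of Delort \cite{De}. We recall its proof in the form given by Schochet \cite{Sch1}.

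\begin{lemma}\label{L.delort}
Let $\omega^k$ be Yudovich solutions whose initial data converge in $\calX$ to $\omega_0$. Along a subsequence, $K*\omega^k\to K*\omega$ in $C([0,T];L^1(B_R))$ for all $T$ and $R$, where $\omega$ is a weak solution with initial data $\omega_0$.
\end{lemma}

\begin{proof}
The second moment and $\calW$ are conserved, and are bounded in $k$. As in step 1 above, $\omega^k(t)\otimes\omega^k(t)$ gives mass at most $C/|\ln r|$ to $\{|x-y|\le r\}$ for $r\le\frac12$. The kernel in \eqref{weak} is bounded, and it is continuous off the diagonal. So a subsequence converges in the Wasserstein distance $W_1$, locally uniformly in time, and \eqref{weak} passes to the limit. Finally, $\|K*(\mu-\mu')\|_{L^1(B_R)}\le C_RW_1(\mu,\mu')^{1/2}$ for probability measures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
1. Let $\bar\omega_0\in\calX$ be bounded, with Yudovich velocity $\bar v$, and let $k\in\mathbb N$. By Theorem \ref{T2} and Lemma \ref{L.data}, there is $r_k(\bar\omega_0)\in(0,1/k)$ with the following property. If $d(\omega_0,\bar\omega_0)<r_k(\bar\omega_0)$, if $(a^n)$ is well prepared for $\omega_0$, and if $n\e_n\to0$, then
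\begin{equation}\label{near}
\limsup_{n\to\infty}\sup_{0\le t\le k}\Big\|\frac{j(u_n(t))}{2\pi n}-\bar v(t)\Big\|_{L^1+L^2}\le\frac1k .
\end{equation}
Taking $\bar\omega_0=\omega_0$ proves \eqref{conv} for bounded $\omega_0$.

2. Define
\[
\calG:=\bigcap_{k\ge1}\ \bigcup_{\bar\omega_0\ \mathrm{bounded}}\{\omega_0\in\calX:\ d(\omega_0,\bar\omega_0)<r_k(\bar\omega_0)\}.
\]
This is a $G_\delta$ set containing all bounded densities, so it is dense. Given $\omega_0\in\calG$, choose bounded $\bar\omega_0^k$ with $d(\omega_0,\bar\omega_0^k)<r_k(\bar\omega_0^k)$. Let $\bar v^k$ be the corresponding velocities, and let $\omega$ be a weak solution provided by Lemma \ref{L.delort}.

Applying \eqref{near} to one well-prepared sequence, we see that $\|\bar v^k(t)-\bar v^l(t)\|_{L^1+L^2}\le\frac1k+\frac1l$ for $t\le\min(k,l)$. Letting $l\to\infty$ gives $\|\bar v^k(t)-K*\omega(t)\|_{L^1+L^2}\le\frac1k$ for $t\le k$. Together with \eqref{near}, this proves \eqref{conv} for every well-prepared sequence.
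\end{proof}

\begin{remark}
A generic element of $\calG$ is singular with respect to Lebesgue measure. Indeed, \eqref{iid} and \eqref{smear}, used with circles of radius $1/n$, show that measures carried by finitely many circles are dense in $\calX$. So for each $k$, the measures that give mass greater than $1-1/k$ to some open set of area less than $1/k$ form a dense open set.
\end{remark}

\subsection{random initial data}

\begin{theorem}\label{T.random}
Let $\omega_0\in\calX$ and $n\e_n\to0$. Let $b_1,z_1,b_2,z_2,\ldots$ be independent, where each $b_k$ has law $\omega_0$ and each $z_k$ has law $\eta$. Let $u_n$ solve \eqref{nls} with data \eqref{data}.

\emph{(i)} If $\omega_0\in\calG$ and $a^n_k=b_k$, then \eqref{conv} holds almost surely.

\emph{(ii)} For any $\omega_0\in\calX$, there are a weak solution $\omega$ with initial data $\omega_0$ and a deterministic sequence $\delta_n\to0$ such that, if $a^n_k=b_k+\delta_nz_k$, then almost surely
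\[
\frac{j(u_n)}{2\pi n}\to K*\omega\qquad\mbox{in }C([0,T];L^1(B_R))\mbox{ for all }T,R .
\]
\end{theorem}

\begin{proof}
Part (i) follows from \eqref{iid} and Theorem \ref{T1}.

For (ii), Lemma \ref{L.delort} provides $s_l\to0$ such that the Yudovich velocities $v^l$ with initial vorticity $\omega_0*\eta_{s_l}$ converge to $K*\omega$, for some weak solution $\omega$. Let $y_{n,l}$ be the quantity $y(0)$ of Theorem \ref{T2}, for the velocity $v^l$ and for vortices placed at the points $b_k+s_lz_k$, $k\le n$. By that theorem there is $\sigma_l>0$ such that $y_{n,l}\le\sigma_l$ implies
\[
\sup_{0\le t\le l}\Big\|\frac{j(u_n(t))}{2\pi n}-v^l(t)\Big\|_{L^1+L^2}\le\frac1l .
\]
For fixed $l$, \eqref{iid} and Lemma \ref{L.data} show that $y_{n,l}\to0$ almost surely. Choose an increasing sequence $n_l$ such that
\[
\operatorname{Prob}\big(y_{n,l}>\sigma_l\mbox{ for some }n\ge n_l\big)\le2^{-l},
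\]
and set $\delta_n=s_l$ for $n_l\le n<n_{l+1}$. The Borel-Cantelli lemma completes the proof.
\end{proof}

\subsection{failure of the limit when $n\e$ is of order one}

In this regime the flow is expected to be compressible, as noted in \cite{Se1}. We check that this is visible in the vorticity.

\begin{proposition}\label{P.sharp}
Let $\omega_0\in C_c^\infty$ be a radial probability density, so that it is a stationary solution of \eqref{Euler}. Let $(a^n)$ be well prepared for $\omega_0$, and assume that $n\e_n\to\lambda\in(0,\infty)$. Then for all sufficiently small $t>0$, the vorticities $\frac1{2\pi n}\curl j(u_n(t))$ do not converge to $\omega_0$ in the sense of distributions.
\end{proposition}

\begin{proof}
1. Write $v=K*\omega_0=s(r)e_\vartheta$, so that $\dv(v\otimes v)=-\nabla p$ with $\nabla p=r^{-1}s^2e_r$. Let $A=Nv$ and $h(t)=N^{-2}H(u_n(t),A)$. Since $|\ln\e_n|=o(n)$, Lemma \ref{L.data} gives $h(0)\to0$. We have $\|\rho-1\|_2\le C\sqrt h$ and $|j_A|\le|u||\nabla_Au|$, so Lemma \ref{L.id} gives $h'\le C(h+\sqrt h)$. Hence $\sqrt{h(t)}\le Ct+o(1)$ on $[0,1]$.

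2. We write $g=O_k$ if $|\int g(t)\varphi|\le C_\varphi t^k+o(1)$, uniformly on $[0,1]$, for every $\varphi\in C_c^\infty$. Let $q:=j/N-v$. By step 1,
\[
q=O_1,\qquad N^{-2}T_A=O_2,\qquad N^{-2}\Big(\frac{\rho^2-1}{4\e^2}-\frac{\Delta\rho}4\Big)=O_1 .
\]
Since $\p_t\rho=-\dv q$, we have $\rho-1=O_2$. Therefore
\begin{equation}\label{expand}
N^{-2}\nabla u\otimes\nabla u=v\otimes v+q\otimes v+v\otimes q+O_2 .
\end{equation}
The momentum equation now gives $\p_tq=\nabla p+O_1$, and so $q=t\nabla p+O_2$.

3. Let $\Xi=\chi(r)x^\perp$, where $\chi$ is a smooth nonincreasing cutoff equal to $1$ on a ball containing the support of $\omega_0$. Then $\Xi=\nabla^\perp\psi$ for some $\psi\in C_c^\infty$. Testing the momentum equation against $\Xi$ and using \eqref{expand},
\[
\frac d{dt}\int\Xi\cdot q=t\int\nabla\Xi:(\nabla p\otimes v+v\otimes\nabla p)+O(t^2)+o(1)=t\int\chi's^3\,dx+O(t^2)+o(1).
\]
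It follows that
\[
\int\psi\Big(\frac{\curl j(u_n(t))}{2\pi n}-\omega_0\Big)=-\int\Xi\cdot q=-\frac{t^2}2\int\chi's^3\,dx+O(t^3)+o(1).
\]
The last integral is negative, because $s=1/(2\pi r)$ on the support of $\chi'$.
\end{proof}

\end{document}
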